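# The exact exponent of sublinear-time planted coloring and community detection

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how much of a sparse random graph must be read to find a planted partition. Consider any stochastic block model with constant expected degree $d$ and second eigenvalue of modulus $\theta\in(0,1)$. Planted $k$-coloring is the case $\theta=1/(k-1)$.

If $d\theta^4\le1$, detection and recovery need $n^{1-o(1)}$ adaptive probes, although near-linear time suffices whenever $d\theta^2>1$. If $d\theta^4>1$, their complexity is $\widetilde\Theta(n^\gamma)$, where $\gamma=\log d/(2\log(d\theta^2))$. We also determine the trade-off for clustering oracles: query time $q$ can be achieved with preprocessing $n/q^{1/\gamma-1}$ and no less, up to logarithmic factors. The detection results also hold for the noisy parity problem, whose exponent was open. The lower bounds are unconditional and apply to fully adaptive algorithms.

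## 1. Introduction

### 1.1 The model

Fix $k\ge2$, a positive probability vector $\pi$ on $[k]$, a number $d>1$, and a symmetric nonnegative matrix $W$ with $\sum_b\pi_bW(a,b)=1$ for every $a$. Put $p=d/n$.

Under the planted law $\mathbb P$, the vertices $v\in[n]$ get independent labels $\sigma_v\sim\pi$. Each pair $uv$ is then an edge of $G$ independently with probability $pW(\sigma_u,\sigma_v)$. The null law $\mathbb P_0$ is $G(n,p)$. The condition on $W$ gives all labels the same expected degree. Without it, degrees alone reveal information about the labels.

Let $\mathcal H$ be the space of mean-zero functions in $L^2(\pi)$. Define the self-adjoint operator $T$ on $\mathcal H$ by
$$(T\psi)(a)=\sum_b\pi_bW(a,b)\psi(b).$$
Put $\theta=\|T\|$, and assume $0<\theta<1$. In the *planted partition model*, $\pi$ is uniform and $W(a,b)$ depends only on whether $a=b$. *Planted $k$-coloring*, for $k\geq3$, is the case $W(a,a)=0$, and has $\theta=1/(k-1)$.

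A *probe* returns the set of neighbors of a chosen vertex. It simulates a degree, neighbor or pair query. Conversely, with high probability every probe can be simulated by $O(\log n)$ neighbor queries.

An *oracle* preprocesses the graph and then answers queries $v\mapsto\hat\sigma_v$, consistently with one labeling $\hat\sigma:[n]\to[k]$. The *advantage* of a labeling $\hat\sigma$ of a set $U$ is
$$\operatorname{adv}(\hat\sigma)=\frac1{|U|}\max_{a,b}\Big|\sum_{v\in U:\ \hat\sigma_v=b}\big(\mathbf 1[\sigma_v=a]-\pi_a\big)\Big|.$$
For uniform $\pi$, agreement $1/k+c$ up to a permutation of the labels implies advantage at least $c/k$.

Our algorithms know the model parameters and use unit-cost arithmetic. Our lower bounds count only probes. The notation $\widetilde O$ hides powers of $\log n$, and "whp" means with probability $1-o(1)$.

### 1.2 Previous results

With access to the whole graph, constant advantage is efficiently achievable above the Kesten–Stigum threshold $d\theta^2=1$. This was predicted in [7] and proved in [12, 13, 2], and near-linear time suffices [2]. For planted coloring with large $d$, efficient recovery goes back to Alon and Kahale [3].

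Wrzos-Kaminska [18] gave the first sublinear coloring oracle in the adversarial model of David and Feige [6]. On $\lambda$-expanders with $\lambda/d$ sufficiently small, it uses time $\widetilde O(n^{1/2+O(1/\log(d/\lambda))})$ and mislabels an $O(\sqrt{\lambda/d})$ fraction of the vertices. For clusterable graphs, the oracles of [8, 10] have query time $n^{\delta+c}$ and preprocessing time $n^{1-\delta+c}$ for $\delta\le1/2$, where $c>0$ depends on the noise. A lower bound on the related memory–time trade-off is known for a restricted class of algorithms [15].

The birthday argument of Goldreich and Ron [9] gives lower bounds of order $\sqrt n$. Chiplunkar, Kapralov, Khanna, Mousavifar and Peres [5] proved a lower bound of $n^{1/2+\Omega(\varepsilon)}$ for *noisy parities* with noise rate $\varepsilon$. This problem is the edge-signed analogue of the two-community model. Peng and Shen [14] extended the bound to more classes.

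The closest work is that of Wan and Xu [17], also on noisy parities. Put $c=\log(1/\theta)/\log d$. They show that $n^{1/2+2c+\varepsilon}$ probes suffice for detection when $d\theta^4>1$, and give a heuristic for the smaller exponent $1/(2-4c)$. They leave open both the true exponent and the existence of a sublinear algorithm when $d\theta^4\le1$.

To our knowledge, matching exponents were not known at a fixed positive noise level in any of these models.

### 1.3 Results

When $d\theta^4>1$, put
$$\gamma=\frac{\log d}{2\log(d\theta^2)}\in\Big(\frac12,1\Big).$$
Below, $\varepsilon>0$ is any fixed number, and $C$ depends only on $\varepsilon$ and the model.

**Theorem 1 (detection).**

1. If $d\theta^4>1$, then $\mathbb P$ and $\mathbb P_0$ can be distinguished with error $o(1)$ in time $\widetilde O(n^\gamma)$. For every algorithm making at most $n^\gamma/\log^Cn$ probes, the two transcript distributions have total variation distance $o(1)$.
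2. If $d\theta^4\le1$, that distance is $o(1)$ for every algorithm making at most $n^{1-\varepsilon}$ probes.

**Theorem 2 (oracles).**

1. Let $d\theta^4>1$ and $n^\varepsilon\le q\le n^\gamma$. There is an oracle with query time $\widetilde O(q)$ and preprocessing time and space $\widetilde O(nq^{1-1/\gamma})$ whose advantage is $\Omega(1)$ whp. In the planted partition model with $d\theta^2\ge200k+1$, it whp mislabels at most a $50/(d\theta^2-1)$ fraction of the vertices, up to a permutation of the labels.
2. Let $d\theta^4>1$ and $n^\varepsilon\le q\le n^\gamma/\log^Cn$. Every oracle with at most $q$ probes per query and at most $nq^{1-1/\gamma}/\log^Cn$ preprocessing probes has advantage $o(1)$ whp.
3. Let $d\theta^4\le1$. Every oracle with at most $n^{1-\varepsilon}$ probes in preprocessing and in each query has advantage $o(1)$ whp.

The oracle lower bounds follow from a stronger statement, in which the algorithm decides which vertices to label.

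**Theorem 3 (the cost of $m$ labels).** Let $d\theta^4>1$ and $\log^Cn\le m\le n^{1-\varepsilon}$. Suppose an algorithm makes at most $m(n/m)^\gamma/\log^Cn$ probes and then labels $m$ vertices of its own choice. Then its advantage is $o(1)$ whp.

Theorem 2 with $q=(n/m)^\gamma$ shows that this is tight up to logarithmic factors.

**Theorem 4 (noisy parities).** Theorem 1 also holds for noisy parities on random regular graphs [5] and on unions of random matchings [17]. These models are defined in Section 6.

Since $\gamma=1/(2-4c)$, Theorem 4 proves the exponent suggested by Wan and Xu. It also rules out $n^{1-\varepsilon}$ probes in the range they left open.

A random planted $k$-coloring can therefore be partially recovered in time $n^{1-\Omega(1)}$ **if and only if $d>(k-1)^4$**. The optimal exponent is then
$$\frac12+\frac{\log(k-1)}{\log d-2\log(k-1)}.$$
So a correction to $1/2$ of the form found in [18] is necessary on random instances. For three colors, the Kesten–Stigum threshold is $d=4$ and the sublinear threshold is $d=16$.

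In general the exponents depend only on $d$ and $\theta$, and efficient algorithms attain them. In contrast, when the whole graph is visible and $k$ is large, exhaustive search succeeds below the Kesten–Stigum threshold [4].

Our results concern random instances, not the adversarial model of [6]. When $d\theta^4\le1$ we prove a lower bound of $n^{1-o(1)}$, not $\Omega(n)$.

### 1.4 The method

Two breadth-first trees of depth $r$ are joined by about $d^{2r}/n$ edges. The root labels change this count by a factor of about $1\pm\theta^{2r}$. The change exceeds the fluctuations when $d^r\gg n^\gamma$. This is the sphere comparison of Abbe and Sandon [1], and it gives the heuristic exponent of [17]. Our oracle grows many smaller trees, no two of which can be compared reliably, and combines the weak comparisons spectrally.

The main difficulty is the lower bound. An algorithm with nearly $n^\gamma$ probes sees polynomially many overlapping cycles and can adapt to them. The likelihood ratio is close to $1$ only because of cancellation between edges and non-edges.

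Section 2 proves a martingale inequality that preserves this cancellation under arbitrary adaptivity. It bounds all components of the likelihood at once by explicit positive weights. Sections 3 and 4 then bound these weights combinatorially.

## 2. The likelihood ratio of an adaptive algorithm

In Sections 2–4 we assume $d\theta^4>1$ and $\theta<1$, and we use only the inequality $\|T\|\le\theta$. Our bounds are uniform over algorithms, so we may fix the algorithm's random bits.

Break a probe of $v$ into *steps*. Each step inspects one pair $e=\{v,u\}$ that has not been inspected before. A vertex becomes *seen* when its probe begins or when an edge at it is found. Thus $v$ is always seen.

A found edge is a *tree edge* if $u$ was unseen, in which case $v$ is the parent of $u$. Otherwise it is a *collision*. Let $H$ be the graph of seen vertices and found edges. Its tree edges form a rooted forest.

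Put $h=W-1$, $h_e(\sigma)=h(\sigma_u,\sigma_v)$, and $\xi_e=(\mathbf 1[e\in G]-p)/(1-p)$. Under $\mathbb P_0$, given the past,
$$\mathbb E_0\xi_e=0,\qquad \mathbb E_0\xi_e^2\le2p,\qquad|\xi_e|\le1,\qquad|\xi_e|\le2p\ \text{ on a non-edge}.\tag{1}$$
The likelihood of the transcript is
$$f(\sigma):=\frac{\mathbb P(\text{transcript}\mid\sigma)}{\mathbb P_0(\text{transcript})}=\prod_{e\text{ inspected}}\big(1+\xi_eh_e(\sigma)\big).$$

Write $f=\sum_{A\subseteq[n]}f_A$ for its Efron–Stein decomposition in $L^2(\pi^{\otimes n})$. The component $f_A$ depends only on the coordinates in $A$ and has mean zero in each of them. The constant $f_\emptyset$ is the likelihood ratio of the transcript.

A step replaces $f_A$ by $f_A+\xi_e(h_ef)_A$. Let
$$\mathcal N(A)=\{B:\ A\triangle B\subseteq e\subseteq A\cup B\}.$$
This relation is symmetric, and $|\mathcal N(A)|\le4$.

We have $(h_ef_B)_A=0$ unless $B\in\mathcal N(A)$. Indeed, multiplication by $h_e$ acts only on the coordinates in $e$, and $h_ef_B$ has mean zero in each coordinate of $e\setminus B$. In all cases $\|(h_ef_B)_A\|\le\|h\|_\infty\|f_B\|$.

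If $u\in A$ and $v\notin A$, call $B=(A\setminus\{u\})\cup\{v\}$ the *shift* of $A$. In this case $(h_ef_B)_A$ is obtained by applying $T$ to one coordinate of $f_B$, so
$$\|(h_ef_B)_A\|\le\theta\|f_B\|.\tag{2}$$

### 2.1 The weights

Set
$$\delta=\frac1{\log n},\qquad t=4\log^2n,\qquad K=\log^5n,\qquad z=\frac{\theta^2}{(1-\delta)^3}.$$
Let $\mathcal V$ be a set of inspected pairs, which need not be edges, and let $\mathcal E\subseteq E(H)$. Call $(\mathcal V,\mathcal E)$ *admissible for $A$* if
$$\deg_{\mathcal V}(x)+\deg_{\mathcal E}(x)+\mathbf 1_A(x)\ne1\qquad\text{for all }x\in[n].$$
Let $s(\mathcal V)$ be the number of seen vertices that $\mathcal V$ touches. Let $\operatorname{col}(\mathcal E)$ be the number of collisions in $\mathcal E$. Define
$$w(A)=K^{|A|}\sum_{\mathcal V}(K^3p)^{|\mathcal V|}K^{3s(\mathcal V)}\max_{\mathcal E}\ z^{|\mathcal E|}K^{3\operatorname{col}(\mathcal E)}.\tag{3}$$
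The maximum is over those $\mathcal E$ for which $(\mathcal V,\mathcal E)$ is admissible for $A$. It is $0$ if there are none.

As in Rosenthal's inequality, the sum accounts for variance and the maximum accounts for large jumps. The essential feature is that a tree edge contributes only $z=(1+o(1))\theta^2$, with no logarithmic factor.

**Lemma 5.** Let $w$ and $w'$ be the weights before and after a step, and let $B\in\mathcal N(A)$.

(a) In either outcome, $w'(A)\ge w(A)+Kp\,w(B)$.

(b) If $e$ is an edge, then $w'(A)\ge zKw(B)$, unless $e$ is a tree edge and $B$ is the shift of $A$. In that exceptional case, $w'(A)\ge\max\{zw(B),Kw(A)\}$.

*Proof.* Suppose $(\mathcal V,\mathcal E)$ is admissible for $B$. Adding $e$ to either set makes it admissible for $A$. To see this, note that the condition could fail only at some $x\in e\setminus A$ that had degree zero. But such an $x$ lies in $B$, which contradicts admissibility for $B$.

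The terms of $w'(A)$ with $e\notin\mathcal V$ sum to at least $w(A)$. The terms with $e\in\mathcal V$ sum to at least $K^{|A|-|B|}K^3p\,w(B)$. Since $|A|-|B|\ge-2$, this proves (a).

If $e$ is an edge, adding it to $\mathcal E$ gives $w'(A)\ge zK^{|A|-|B|}w(B)$. If $e$ is a collision, we gain a further factor $K^3$.

Now let $e$ be a tree edge. If $u\in B$, then every $\mathcal V$ contributing to $w(B)$ touches $u$, because $u$ had no found edges. As $u$ becomes seen, we again gain $K^3$. If $u\notin B$, then $u\in A$, and $|A|>|B|$ unless $B$ is the shift of $A$.

Finally, in the exceptional case $u\in A$. So every term of $w(A)$ gains a factor $K^3$ when $u$ becomes seen. ∎

By (a) and induction, $w(A)=0$ implies $f_A=0$. Define $R(A)=\|f_A\|^2/w(A)$, with $0/0=0$.

### 2.2 The martingale inequality

**Proposition 6.** At the end of any adaptive algorithm, $\mathbb E_0\max_AR(A)\le1+o(1)$.

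*Proof.* Consider one step, and let $R'$ denote the ratios after it. Put
$$\bar R=\max\Big\{R(A),\ (1-\delta)\max_{B\in\mathcal N(A)}R(B)\Big\}.$$
We claim that
$$\mathbb E_0\big[R'(A)^t\mid\text{past}\big]\le\bar R^{\,t}.\tag{4}$$

Let $a=w(A)$ and $b=\max_{B\in\mathcal N(A)}w(B)$. The claim is immediate if $\bar R=0$ or $b=0$. Otherwise, rescale $f$ so that $\bar R=1$. Put $x=f_A$, $y=(h_ef)_A$ and $\xi=\xi_e$. Then
$$\|x\|^2\le a,\qquad\|f_B\|^2\le\frac{w(B)}{1-\delta}\quad(B\in\mathcal N(A)),\qquad\|y\|^2\le C_0b,$$
where $C_0=1+32\|h\|_\infty^2$.

*Case 1: $a\ge9C_0t^2b$.* We have $\|x+\xi y\|^2\le a(1+\zeta)$, where
$$\zeta=\frac{2\xi\langle x,y\rangle+\xi^2C_0b}{a},\qquad|\zeta|\le3|\xi|\sqrt{C_0b/a}\le\frac1t.$$
By (1), and since $t^2=o(K)$,
$$\mathbb E_0(1+\zeta)^t\le1+t\,\mathbb E_0\zeta+t^2\,\mathbb E_0\zeta^2\le1+20C_0t^2pb/a\le1+Kpb/a.$$
Lemma 5(a) gives $w'(A)\ge a(1+Kpb/a)$ in either outcome, and (4) follows.

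*Case 2: $a<9C_0t^2b$.* We show that $R'(A)\le1$ in every outcome. On a non-edge,
$$\|x+\xi y\|^2\le a+4p\sqrt{C_0ab}+4p^2C_0b\le a+Kpb\le w'(A).$$
On an edge for which the exception in Lemma 5(b) does not arise,
$$\|x+\xi y\|^2\le2a+2C_0b\le20C_0t^2b\le zKb\le w'(A).$$
In the exceptional case, (2) shows that the shift $B$ contributes to $y$ a vector of norm at most
$$\theta\sqrt{w(B)/(1-\delta)}\le(1-\delta)\sqrt{w'(A)}.$$
By Lemma 5(b), both $x$ and the other contributions to $y$ have norm $O(K^{-1/2})\sqrt{w'(A)}$. Since $K^{-1/2}=o(\delta)$, again $R'(A)\le1$. This proves (4).

Now let $\Phi=\sum_AR(A)^t$, which initially equals $1$. We have $(1-\delta)^t\le n^{-4}$. So summing (4) over $A$ gives
$$\mathbb E_0[\Phi'\mid\text{past}]\le(1+4n^{-4})\Phi.$$
Marking a vertex as seen at the start of its probe cannot increase $\Phi$. There are at most $n^2$ steps, so at the end $\mathbb E_0\Phi\le1+o(1)$. The proposition follows from $\max_AR(A)\le\Phi^{1/t}$ and Jensen's inequality. ∎

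## 3. The explored graph

Suppose the algorithm makes at most $Q$ probes. Put $N=Q\log^4n$, and assume $N\le n^{1-\eta}$ for a constant $\eta>0$. Set
$$L=\log^3n,\qquad\ell_0=\lfloor(\eta/8)\log_dn\rfloor,\qquad J=\lceil2/\eta\rceil.$$
The symbols $\Lambda,\Lambda',\Lambda_1$ denote quantities of size $\log^{O(1)}n$, which may change from line to line. Their exponents depend only on $\eta$ and the model.

Let $g(c)$ be the length of a shortest cycle of $H$ through the vertex $c$, or $\infty$ if there is none. Call the final transcript *good* if the following hold.

* **(G1)** For every $\ell$, each ball of radius $\ell$ in $H$ has at most $Ld^\ell$ vertices. In particular, $|V(H)|\le N$.
* **(G2)** $\sum_{c\in V(H)}d^{-g(c)}\le\log^2n$.
* **(G3)** Every connected subgraph of $H$ with at most $\ell_0$ edges is a tree and contains at most $J$ collisions.

**Lemma 7.** Under $\mathbb P$, the transcript is good whp.

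*Proof.* (G1). Condition on $\sigma$. Whp every vertex has conditional expected degree at most $d'=d+n^{-1/3}$. Expose the breadth-first layers $F_0,F_1,\dots$ of $G$ around a vertex. While $|F_s|\le Ld^s$, Bernstein's inequality gives
$$|F_{s+1}|\le d'|F_s|+\sqrt{Ld^s}\log n$$
except with probability $n^{-\omega(1)}$. Iterating gives $|F_s|=O(\sqrt L\log n)\,d^s=o(L)\,d^s$ for all $s\le\log_dn$. A union bound proves (G1), even for $G$ itself.

(G2). The expected number of pairs consisting of an $\ell$-cycle of $G$ and a vertex on it is at most $d^\ell(1+\operatorname{tr}T^\ell)\le kd^\ell$. So the vertices with $g(c)\le\log_dn$ contribute $O(\log n)$ in expectation. The other vertices contribute at most $1$. Apply Markov's inequality.

(G3). A violation gives one of the following:

* a cycle of length at most $\ell_0$ with $j$ collisions, where $1\le j\le J$;
* a connected subgraph with at most $\ell_0$ edges and exactly $j=J+1$ collisions.

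Deleting these collisions leaves $j'$ subtrees of the forest. We have $j'\le j$ in the first case and $j'\le j+1$ in the second.

Describe the top vertex of each subtree by its rank in the order in which vertices were seen. Describe each endpoint of a collision by its top vertex, together with its rank among the descendants within depth $\ell_0$ of that top vertex. Under (G1), there are $O(N^{j'}D^{2j})$ descriptions, where $D=Ld^{\ell_0}$.

Fix a description. Both endpoints of a collision are seen before it is inspected. So the past determines whether the next step could produce one of the $j$ described collisions. Given $\sigma$ and the past, such a step finds an edge with probability $O(1/n)$. The description is therefore realized with probability $O(n^{-j})$.

Since $ND^2/n\le n^{-\eta/2}$, the two cases have total probability $O(n^{-\eta/2})+O(Nn^{-\eta(J+1)/2})=o(1)$. ∎

For the rest of this section, fix a good transcript. The next lemma is a version of Haagerup's inequality for trees.

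**Lemma 8.** The matrix $\Gamma(x,y)=d^{-\operatorname{dist}_H(x,y)/2}$ on $V(H)$ has operator norm at most $\Lambda$.

*Proof.* Let $P(x,y)=\mathbf 1[y\text{ is the parent of }x]$. The matrix $P^a$ has row sums at most $1$ and column sums at most $Ld^a$. Hence $\|P^a\|\le\sqrt{Ld^a}$. With $\ell_1=\lceil2\log_dn\rceil$, the matrix
$$\Gamma_0=\sum_{0\le a,b\le\ell_1}d^{-(a+b)/2}P^a(P^{\top})^b$$
therefore has norm at most $(\ell_1+1)^2L$. The adjacency matrix $Z$ of the collisions has norm at most $Ld$.

By (G3), a path of length at most $\ell_1$ has at most $J'=J\lceil\ell_1/\ell_0\rceil=O(1)$ collisions. Between collisions, it goes up and then down the forest. Thus, entrywise,
$$0\le\Gamma\le\sum_{j=0}^{J'}\Gamma_0(Z\Gamma_0)^j+\frac1n\mathbf 1\mathbf 1^\top.$$
The last term covers pairs at distance greater than $\ell_1$, and has norm at most $1$. ∎

For $A,Y\subseteq V(H)$, let $\tau(A,Y)$ be the least size of a set $\mathcal E\subseteq E(H)$ such that $\deg_{\mathcal E}+\mathbf 1_A+\mathbf 1_Y$ never equals $1$. Put $\tau(A,Y)=\infty$ if there is no such set. Below, factors with exponent zero are read as $1$.

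**Lemma 9.** Let $U\subseteq V(H)$ have size $m$. For all $i,j\ge0$,
$$\sum_{\substack{A\subseteq U,\ |A|=i\\Y\subseteq V(H),\ |Y|=j}}d^{-\tau(A,Y)/2}\le\Lambda^{i+j}(m/i)^{i/2}(N/j)^{j/2}.$$

*Proof.* Place an $A$-token on each vertex of $A$ and a $Y$-token on each vertex of $Y$. Take an optimal $\mathcal E$. In each component of $(V(H),\mathcal E)$, we split the tokens into groups of size one, two or three. Each group gets a center $c$.

* If the component has exactly one token, it has an edge and at most one leaf. So it contains a cycle. Join the token to that cycle by a shortest path in the component, and let $c$ be the end of that path.
* If the number of tokens is even, pair them by paths of minimum total length. These paths are edge-disjoint, since otherwise re-pairing would shorten them. Take any vertex of a path as its center.
* If the number is odd and at least three, pair all but one token in this way. Join the last token to the union of the paths by a shortest path. This turns one pair into a triple, centered at the meeting vertex.

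The cost of a group is the sum of the distances from its center to its tokens, plus $g(c)$ for a group of size one. By edge-disjointness, the total cost is at most $\tau(A,Y)$. Distinct triples lie in distinct components, so they have distinct centers.

For $\alpha,\lambda\ge0$, let $\psi=\Gamma(\alpha\mathbf 1_U+\lambda\mathbf 1)$. The collection of groups determines $(A,Y)$. Summing over all such collections gives
$$\begin{aligned}\sum_{A,Y}\alpha^{|A|}\lambda^{|Y|}d^{-\tau(A,Y)/2}&\le\exp\Big(\sum_c\psi(c)d^{-g(c)/2}+\sum_c\psi(c)^2\Big)\prod_c\big(1+\psi(c)^3\big)\\&\le\exp\big(\|\psi\|_2\log n+2\|\psi\|_2^2\big).\end{aligned}$$
The second line uses Cauchy–Schwarz, (G2), and the inequality $1+x^3\le e^{x^2}$ for $x\geq0$.

Choose
$$\alpha=\frac{\sqrt{i/m}}{\|\Gamma\|\log n},\qquad\lambda=\frac{\sqrt{j/N}}{\|\Gamma\|\log n},$$
with $\alpha=0$ if $i=0$. Then $\|\psi\|_2\le(\sqrt i+\sqrt j)/\log n$, so the sum is at most $e^{2(i+j)}$. Divide by $\alpha^i\lambda^j$ and apply Lemma 8. ∎

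**Lemma 10.** Let $Y\subseteq V(H)$ have size $j$. Consider the sets $\mathcal V$ of inspected pairs that touch every vertex of $Y$ and have all their degree-one vertices in $Y$. For every $\Lambda$ there is a $\Lambda'$ such that
$$\sum_{\mathcal V}(\Lambda/n)^{|\mathcal V|}\le(1+o(1))(\Lambda'j/n)^{j/2}.$$

*Proof.* Suppose $\mathcal V$ has $\nu\ge1$ pairs, and touches $a$ seen vertices outside $Y$ and $b$ unseen vertices. Put $s=j+a\le N$.

Counting degrees shows that the half-integer $x=\nu-a-b-j/2$ is nonnegative. Every inspected pair has a seen endpoint, so also $\nu\ge2b$. Hence
$$\nu\le j+2a+2x,\qquad b\le a+x+j/2.$$

Since $s+b\le2\nu$, the number of such sets $\mathcal V$ is at most
$$\frac{N^a}{a!}\cdot\frac{n^b}{b!}\binom{s(s+b)}\nu\le(N/s)^a(n/s)^be^{2s}(2es)^\nu.$$
With $\Lambda_1=2e^5\Lambda$, their total weight is at most
$$\Lambda_1^\nu(N/n)^a(s/n)^{x+j/2}\le(\Lambda_1^2j/n)^{j/2}(2\Lambda_1^2N/n)^{a+x}.$$
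Here we used $s^{j/2}\le j^{j/2}e^{a/2}$. The final bound also covers the empty set, for which $j=a=x=0$.

Given $a$ and $x$, there are at most $3^{a+x+j/2}$ choices of $b$, and $b$ determines $\nu$. Sum over $a$ and $x$, using $N/n\le n^{-\eta}$. ∎

## 4. The lower bounds

Put $\beta=1/(2\gamma)\in(1/2,1)$, so that $\theta^2=d^{\beta-1}$.

**Proposition 11.** For a good transcript, a set $U\subseteq V(H)$ of size $m$, and $0<\rho\le1$,
$$\sum_{A\subseteq U}\rho^{|A|}w(A)\le(1+o(1))\sum_{i\ge0}\Big(\Lambda\rho\,(m/i)^\beta\Big)^i\ \sum_{j\ge0}\Big(\Lambda\sqrt{j/n}\,(N/j)^\beta\Big)^j.\tag{5}$$

*Proof.* Let $(\mathcal V,\mathcal E)$ be admissible for $A$. We first bound the number of collisions in $\mathcal E$.

A component of $\mathcal E$ with $\ell>\ell_0$ edges is covered by a walk of length $2\ell$. By (G3), it has at most $3J\ell/\ell_0$ collisions. A smaller component is a tree with at most $J$ collisions. It has a leaf, which must lie in $A$ or be touched by $\mathcal V$. Therefore
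$$\operatorname{col}(\mathcal E)\le3J|\mathcal E|/\ell_0+J(|A|+2|\mathcal V|).$$

Also $s(\mathcal V)\le2|\mathcal V|$. So the corresponding term of (3) is at most $\Lambda^{|A|}(\Lambda/n)^{|\mathcal V|}z_1^{|\mathcal E|}$, where
$$z_1=zK^{9J/\ell_0}=d^{\beta_1-1},\qquad\beta_1=\beta+O\Big(\frac{\log\log n}{\log n}\Big).$$

For each contributing $\mathcal V$, take a maximizing $\mathcal E$ in (3). Let $Y$ consist of those vertices touched by $\mathcal V$ that lie in $A$ or are touched by $\mathcal E$. Admissibility implies that every degree-one vertex of $\mathcal V$ lies in $Y$. It also implies that $\deg_{\mathcal E}+\mathbf 1_A+\mathbf 1_Y$ never equals $1$, so $|\mathcal E|\ge\tau(A,Y)$. Since $z_1<1$, Lemma 10 gives
$$w(A)\le(1+o(1))\Lambda^{|A|}\sum_{Y\subseteq V(H)}(\Lambda|Y|/n)^{|Y|/2}z_1^{\tau(A,Y)}.\tag{6}$$

Write $z_1=(d^{-1/2})^\mu$, where $\mu=2-2\beta_1\in(0,1)$. There are at most $(em/i)^i(eN/j)^j$ pairs $(A,Y)$ of sizes $(i,j)$. Hölder's inequality and Lemma 9 give
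$$\sum_{|A|=i,\,|Y|=j}z_1^{\tau(A,Y)}\le\Lambda^{i+j}\big[(m/i)^i(N/j)^j\big]^{\mu/2+1-\mu}.$$
The exponent $\mu/2+1-\mu$ equals $\beta_1$. We may replace it by $\beta$ after enlarging $\Lambda$, because $n^{\beta_1-\beta}=\log^{O(1)}n$. Substituting into (6) proves (5). ∎

### Detection

Let $Q=n^\gamma/\log^Cn$ and $\eta=1-\gamma$. For large $C$, we have $\Lambda N^\beta/\sqrt n=o(1)$. Since $\beta>1/2$, inequality (5) with $U=\emptyset$ gives $w(\emptyset)\le1+o(1)$ on good transcripts.

Proposition 6 and Lemma 7 now give
$$\mathbb E_0[f_\emptyset^2\mathbf 1_{\rm good}]\le1+o(1),\qquad\mathbb E_0[f_\emptyset\mathbf 1_{\rm good}]=\mathbb P(\text{good})=1-o(1).$$
Thus $f_\emptyset\mathbf 1_{\rm good}\to1$ in $L^2(\mathbb P_0)$, and hence $\mathbb E_0|f_\emptyset-1|\to0$. This is the lower bound in Theorem 1(1).

### Proof of Theorem 3

Let $U$ be the output set, and let the algorithm finish by probing all of $U$. For large $n$, this at most doubles its budget. So we can take
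$$N=2m(n/m)^\gamma/\log^{C-4}n,\qquad\eta=\varepsilon(1-\gamma).$$
The quantity $\Lambda$ in (5) does not depend on $C\geq5$. Define $\rho$ by $(\Lambda\rho)^{1/\beta}=\rho/\log n$. Since $\beta<1$, we have $\log^{-O(1)}n\le\rho\le1$.

For fixed $0<\kappa\le1$ and all $x\geq0$, we have $(x/i)^{\kappa i}\le2^{-\kappa i}e^x$. Hence $\sum_i(x/i)^{\kappa i}=O(e^x)$. The two sums in (5) have this form, with $\kappa=\beta$ and $\kappa=\beta-1/2$ respectively, and with
$$x_1=(\Lambda\rho)^{1/\beta}m,\qquad x_2=\Big(\frac{\Lambda^2N^{2\beta}}n\Big)^{\frac1{2\beta-1}}=m\Big(\Lambda^2\big(2\log^{4-C}n\big)^{2\beta}\Big)^{\frac1{2\beta-1}}.$$
For large $C$, both are $o(\rho m)$, and $\rho m\to\infty$. So on good transcripts,
$$\sum_{A\subseteq U}\rho^{|A|}w(A)\le e^{o(\rho m)}.$$

Fix $c\in(0,1)$, labels $a,b$, and $\lambda=\pm c\rho/4$. Consider the positive function
$$F(\sigma)=\prod_{v\in U:\ \hat\sigma_v=b}\Big(1+\lambda\big(\mathbf 1[\sigma_v=a]-\pi_a\big)\Big).$$
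Its components satisfy $\|F_A\|\le|\lambda|^{|A|}$, and they vanish unless $A\subseteq U$. By Cauchy–Schwarz and Proposition 6,
$$\begin{aligned}\mathbb E[F\mathbf 1_{\rm good}]=\mathbb E_0[\langle f,F\rangle\mathbf 1_{\rm good}]&\le(1+\lambda^2/\rho)^{m/2}\,\mathbb E_0\Big[\mathbf 1_{\rm good}\Big(\sum_{A\subseteq U}\rho^{|A|}\|f_A\|^2\Big)^{1/2}\Big]\\&\le\exp\big(c^2\rho m/32+o(\rho m)\big).\end{aligned}$$

If the advantage is at least $c$, then one of the $2k^2$ choices of $(a,b,\lambda)$ gives
$$F\ge\exp(|\lambda|cm-\lambda^2m)\ge\exp(3c^2\rho m/16).$$
By Markov's inequality and Lemma 7, this has probability $o(1)$. ∎

### The remaining lower bounds

For Theorem 2(2), let $C_1$ be the constant from Theorem 3, and put
$$m=\big\lfloor n/(2q\log^{C_1}n)^{1/\gamma}\big\rfloor.$$
For large $C$, this $m$ lies in the range of Theorem 3, and the preprocessing makes at most $mq$ probes.

Run the preprocessing, and then query a uniformly random set of $m$ vertices. This uses at most $2mq\le m(n/m)^\gamma/\log^{C_1}n$ probes, so the advantage on the sample is $o(1)$ whp. Since $m\to\infty$, it whp differs by $o(1)$ from the advantage on $[n]$.

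Finally, suppose $d\theta^4\le1$. The proofs used $\theta$ only as an upper bound on $\|T\|$. So we may replace it by a number slightly larger than $d^{-1/4}$, for which $\gamma>1-\varepsilon$. This gives Theorem 1(2). It also gives Theorem 2(3), by taking $q=n^{1-\varepsilon}$ with, without loss of generality, $\varepsilon\le1/2$.

## 5. The algorithms

Now let $\theta=\|T\|$ and $d\theta^4>1$. Put $\phi_a=\mathbf 1_a/\pi_a-1\in\mathcal H$. For $\psi\in\mathcal H$,
$$\langle\phi_a,\psi\rangle=\psi(a),\qquad\sum_b\pi_b\psi(b)\phi_b=\psi,\qquad h(a,\cdot)=T\phi_a.$$
The *census* of a vertex set $S$ is $c(S)=\sum_{v\in S}\phi_{\sigma_v}$. Let $\Pi$ be the orthogonal projection onto the span $\mathcal H_*$ of the eigenvectors of $T$ with eigenvalue $\pm\theta$. Put $k_*=\dim\mathcal H_*$.

Consider the Poisson$(d)$ branching process with root label $a\sim\pi$, in which a child of a vertex labeled $b$ has label $b'$ with probability $\pi_{b'}W(b,b')$. Let $c_s$ be the census of generation $s$. Then $c_{s+1}-dTc_s$ is a martingale difference with covariance $d^{s+1}I$.

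Hence $\Pi c_s/(d\theta)^s$ is an $L^2$-bounded martingale along even $s$. Its Kesten–Stigum limit $X_\infty$ [11] satisfies
$$\mathbb E[X_\infty\mid a]=\Pi\phi_a,\qquad\mathbb E\|X_\infty-\Pi\phi_a\|^2=\frac{k_*}{d\theta^2-1},\qquad\mathbb E[X_\infty\otimes X_\infty]=\varsigma\Pi,\tag{7}$$
where $\varsigma=d\theta^2/(d\theta^2-1)$. Our oracle will estimate this limit at each query vertex, up to one global isometry.

Given $q$, let $r$ be the least even integer with $d^r\ge q$. Let $M=\lceil nq^{-1/\gamma}\log^8n\rceil$. Then
$$M(d\theta^2)^{2r}\ge n\log^8n.\tag{8}$$
Keep $L=\log^3n$, and fix $0<\eta<1/5$ such that $ML^2d^r\le n^{1-\eta}$ for large $n$.

We condition on $\sigma$ and assume $\|c([n])\|\le\sqrt n\log n$, which holds whp. The running times below hold whenever $G$ satisfies the ball bound in (G1), and they can be enforced by a timeout.

### 5.1 Growing a tree

Call a vertex set $D$ *tame* if $|D|\le n^{1-\eta}$ and $\|c(D)\|\le n^{1-\eta}\theta^r$.

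**Lemma 12.** Let $D$ be tame, and suppose no pair outside $D$ has been exposed. Let $F_0,\dots,F_r$ be the breadth-first layers in $G-D$ from a vertex $u\notin D$. The following hold uniformly in $D$ and $u$.

(a) With probability $1-n^{-\omega(1)}$, we have $|F_s|\le Ld^s$ and $\|c(F_s)\|\le L(d\theta)^s$ for all $s\le r$.

(b) Put $X_u=c(F_r)/(d\theta)^r$ if the bounds in (a) hold, and $X_u=0$ otherwise. Then $X_u$ converges in law to $X_\infty$ conditioned on the root label $\sigma_u$, and $\|X_u\|^2$ is uniformly integrable. For two distinct roots, the limits are independent.

*Proof.* The size bound is proved as in Lemma 7. Suppose both bounds hold up to layer $s$, and let $\Omega$ be the set of vertices outside $D\cup F_0\cup\dots\cup F_s$. Since $\theta^r\ge d^{-r/4}\ge n^{-1/4}$,
$$n-|\Omega|=O(n^{1-\eta}),\qquad\|c(\Omega)\|=O(n^{1-\eta}\theta^r).$$

Put $\psi=Tc(F_s)$, so that $\sum_{v\in F_s}W(\sigma_v,b)=|F_s|+\psi(b)$. The vertices of $\Omega$ join $F_{s+1}$ independently. A vertex labeled $b$ does so with probability
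$$1-\prod_{v\in F_s}\big(1-pW(\sigma_v,b)\big)=\big(1-e^{-p|F_s|}\big)+p\psi(b)+O\big(p^2|F_s|(1+\|\psi\|)\big).$$
Multiply by $\phi_b$ and sum over $\Omega$. The three terms contribute, respectively,
$$O(p|F_s|\,\|c(\Omega)\|),\qquad d\psi+O(n^{-\eta}\|\psi\|),\qquad O\big(n^{-\eta}(1+\|\psi\|)\big).$$

So $x_s=c(F_s)/(d\theta)^s$ satisfies
$$x_{s+1}=(T/\theta)x_s+\zeta_{s+1}+O(Ln^{-\eta}),\tag{9}$$
where $\zeta_{s+1}$ is a martingale difference. Since $\mathbb E|F_s|=O(d^s)$, we have $\mathbb E\|\zeta_{s+1}\|^2=O((d\theta^2)^{-s})$. Bernstein's inequality gives
$$\|\zeta_{s+1}\|\le\sqrt L\,\log n\,(d\theta^2)^{-s/2}$$
except with probability $n^{-\omega(1)}$. As $\|T/\theta\|=1$, iterating (9) gives $\|x_{s+1}\|=O(\sqrt L\log n)\le L$. This proves (a) by induction.

For fixed even $s$, we have $(T/\theta)^{r-s}\to\Pi$. Iterating (9) from $s$ to $r$ therefore gives
$$\mathbb E\|X_u-\Pi x_s\|^2\le O\big((d\theta^2)^{-s}\big)+o(1).$$
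The failure event in (a) is negligible here, since all the variables are polynomially bounded.

For fixed $s$, the labeled depth-$s$ neighborhoods of one or two roots converge to independent copies of the branching process. Their sizes have bounded moments of all orders. Letting $s\to\infty$ proves (b). ∎

### 5.2 Preprocessing and detection

Start with $D=\emptyset$. For $i=1,\dots,M$, do the following.

1. Choose a uniformly random root outside $D$.
2. Grow its tree to depth $r$ in $G-D$, and let $S_i$ be the last layer.
3. Add the whole tree to $D$.

By Lemma 12(a) and induction, whp $D$ remains tame throughout. Write $X_i=c(S_i)/(d\theta)^r$. Lemma 12(b) and the weak law for uniformly integrable martingale differences give
$$\frac1M\sum_iX_i\otimes X_i\to\varsigma\Pi\quad\text{in probability}.$$

Define $\mathbf X:\mathcal H\to\mathbb R^M$ by $(\mathbf X\psi)_i=\langle X_i,\psi\rangle$. Then whp $\mathbf X/\sqrt{\varsigma M}=\mathbf V+o(1)$ in operator norm, where $\mathbf V$ is an isometry on $\mathcal H_*$ and vanishes on its orthogonal complement.

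Next, probe all the sets $S_i$. Form the $M\times M$ matrix $\mathbf B$ with zero diagonal and entries
$$\mathbf B_{ij}=e(S_i,S_j)-p|S_i||S_j|\qquad(i\ne j),$$
where $e(\cdot,\cdot)$ counts edges.

Growing a tree exposes only pairs with an endpoint in one of its first $r$ layers. So, given the trees, the pairs between the sets $S_i$ are independent and have their original probabilities. Put $\kappa=p(d\theta)^{2r}$ and $\nu=pL^2d^{2r}$. For $i\ne j$,
$$\mathbb E\mathbf B_{ij}=\kappa\langle X_i,TX_j\rangle,\qquad\operatorname{Var}\mathbf B_{ij}=O(\nu).$$
By (8),
$$\kappa^2M/\nu\ge\log^2n,\qquad\kappa M\ge\log^8n.\tag{10}$$

We use the matrix Bernstein inequality [16]. It says that independent, centered, symmetric $M\times M$ matrices $Z_l$ with $\|Z_l\|\le1$ and $\|\sum\mathbb EZ_l^2\|\le v$ satisfy
$$\Pr\Big[\Big\|\sum Z_l\Big\|\ge x\Big]\le2M\exp\Big(-\frac{x^2}{2v+2x/3}\Big).$$
Take one summand for each vertex pair, so that $v=O(M\nu)$. By (10), whp
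$$\|\mathbf B-\mathbb E\mathbf B\|=O\big(\sqrt{M\nu\log n}+\log n\big)=o(\kappa M).$$
The diagonal of $\kappa\mathbf XT\mathbf X^*$ has norm at most $\kappa L^2=o(\kappa M)$. Hence, whp,
$$\frac{\mathbf B}{\kappa\theta\varsigma M}=\mathbf V(T/\theta)\mathbf V^*+o(1).\tag{11}$$

Under $\mathbb P_0$, the same size and variance bounds hold, and $\mathbb E\mathbf B=0$. So testing whether $\|\mathbf B\|\ge\kappa\theta M/2$ distinguishes the two laws. With $q=n^\gamma$, this completes the proof of Theorem 1.

The matrix in (11) has $k_*$ singular values equal to $1+o(1)$, and the rest are $o(1)$. So $O(\log n)$ rounds of subspace iteration from a random start whp give an $M\times k_*$ matrix $\mathbf Y$ with orthonormal columns and
$$\mathbf Y\mathbf Y^\top=\mathbf V\mathbf V^*+o(1).$$
The matrix $\mathbf B$ is the sum of a matrix with $\widetilde O(Mq)$ nonzero entries and a rank-one matrix. So all of the preprocessing takes time $\widetilde O(Mq)=\widetilde O(nq^{1-1/\gamma})$.

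### 5.3 Queries

For the $o(n)$ vertices $v\in D$, put $\hat X_v=0$. For any other $v$, grow its tree in $G-D$, let $S_v$ be the last layer, and compute
$$\hat X_v=\frac{\mathbf Y^\top y_v}{\kappa\theta\sqrt{\varsigma M}},\qquad\text{where }y_v(i)=e(S_v,S_i)-p|S_v||S_i|.$$
This takes time $\widetilde O(q)$. We store a dictionary for $D$ and the sets $S_i$, and we precompute $\mathbf Y^\top(|S_i|)_i$.

Condition on the preprocessing trees, on $\mathbf Y$, and on the tree of $v$. The coordinates of $y_v$ are then independent, with mean vector $\kappa\mathbf XTX_v$ and variances $O(\nu)$. By (10), $\hat X_v$ has conditional variance $o(1)$. Thus, in probability,
$$\hat X_v=\mathbf Y^\top\mathbf V(T/\theta)X_v+o(1)=\mathbf O\Pi X_v+o(1),$$
where $\mathbf O:\mathcal H_*\to\mathbb R^{k_*}$ is an isometry that does not depend on $v$.

The two-root statement of Lemma 12 and Chebyshev's inequality now show that, in probability,
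$$\text{the empirical law of }(\sigma_v,\mathbf O^{-1}\hat X_v)_{v\in[n]}\text{ converges to the law of }(a,X_\infty).\tag{12}$$

**Rounding in a general model.** The first coordinate of $\hat X_v$ corresponds to a unit vector $\psi\in\mathcal H_*$. By (7), the limit $\langle X_\infty,\psi\rangle$ has conditional mean $\psi(a)$. Since $\psi$ has mean zero and norm one, two of these means differ by at least $1$. Choose a constant $R_0$, uniformly in $\psi$, such that clipping to $[-R_0,R_0]$ changes each mean by at most $1/4$.

Output label $1$ if the first coordinate of $\hat X_v$ exceeds a threshold $t_v$, and label $2$ otherwise. The thresholds are pairwise independent and uniform on $[-R_0,R_0]$, and are generated from a stored seed. By (12) and Chebyshev's inequality, two of the true classes receive label $1$ at rates that differ by at least $1/(4R_0)-o(1)$. So the advantage is $\Omega(1)$ whp.

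**Rounding in the planted partition model.** Here $\mathcal H_*=\mathcal H$. The centers $\mathbf O\phi_a$ are at pairwise distance $\sqrt{2k}$, which we write as $10\varrho$.

Call $v$ *typical* if $\hat X_v$ is within $\varrho$ of its own center. By (7), (12) and Markov's inequality, whp at most a $50/(d\theta^2-1)\le1/(4k)$ fraction of each class is atypical.

As in [18], we choose representatives from a small sample. Sample $\lceil\log n\rceil$ vertices. Call a sampled point *popular* if at least a $1/(2k)$ fraction of the sample lies within $2\varrho$ of it. Whp, every class has a typical sampled point, every such point is popular, and every popular point is within $3\varrho$ of a center.

We can therefore find, by exhaustive search, $k$ popular points at pairwise distances greater than $6\varrho$. They belong to distinct centers. A typical vertex is within $4\varrho$ of its own representative and at distance at least $6\varrho$ from the others. So the nearest representative labels every typical vertex correctly.

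This extra preprocessing costs $\widetilde O(q)$. The proof of Theorem 2 is complete. ∎

## 6. Noisy parities

The underlying multigraph is one of the following.

* **(R)** A $(d+1)$-regular configuration-model graph, with $d\ge2$ [5].
* **(M)** A union of $\Delta\ge3$ independent uniform matchings of size $\lfloor\alpha n/2\rfloor$ between two sets of $n/2$ vertices. Here $0<\alpha\le1$ and $d=\alpha(\Delta-1)>1$ [17].

Under $\mathbb P_0$, the edges carry independent uniform signs. Under $\mathbb P$, there are hidden uniform labels $\sigma_v=\pm1$. Given these labels, the signs are independent, and the sign of $uv$ has mean $\theta\sigma_u\sigma_v$. A probe returns all edges at a vertex, with their signs and slot numbers.

**Lower bound.** Each step now reveals the edges between $v$ and one other vertex $u$, with the seen vertices $u$ taken first. If a loop or multiple edge appears, halt without revealing its signs. This has probability $O(Q/n)=o(1)$ under both laws.

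The likelihood $f$ has the same product form as before, with $h(a,b)=\theta ab$. Here $\xi_e$ is the revealed sign, or $0$ if no sign is revealed. We check (4) in two cases.

* If $u$ is seen, only $o(n)$ partners have been used or excluded. So an edge appears with conditional probability at most $p:=C'/n$, for a constant $C'$. Then (1) holds, and the proof of (4) is unchanged.
* If $u$ is unseen, then $f$ does not depend on $\sigma_u$. For $u\notin A$, we have $y=0$, so $R(A)$ cannot increase. For $u\in A$, we have $x=0$. A non-edge then gives $R'(A)=0$. An edge is covered by the two edge estimates in Case 2, which used the case hypothesis only to bound $x$.

Thus Proposition 6 holds.

The proof of Lemma 7 used three facts, and each holds in (R) and (M).

1. While at most $n^{1-\eta}$ vertices are exposed, a non-root vertex of a breadth-first search has at most $d+O(n^{-\eta})$ children in conditional expectation. Larger balls are irrelevant, because bounded degrees give $|V(H)|\le N$ directly.
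2. The expected number of rooted $\ell$-cycles is $O(d^\ell)$ for $\ell=O(\log n)$.
3. A step between two seen vertices finds an edge with conditional probability $O(1/n)$.

Lemmas 8–10 and Proposition 11 are deterministic. So both detection lower bounds follow as in Section 4.

**Upper bound.** Let $d\theta^4>1$, and let $r$ be least with $(d\theta^2)^{2r}\ge n\log^3n$.

A *trial* grows two disjoint breadth-first trees of depth $r$ through previously unseen vertices. In (M), the two roots are on opposite sides. It then probes the leaves of the first tree.

Let $\mathcal C$ be the set of edges between the two leaf sets. Each $e\in\mathcal C$ determines a path $P_e$ between the roots. Let $S$ be the sum, over $e\in\mathcal C$, of the product of the signs on $P_e$. Run $L^6$ trials, and answer "planted" if some trial has $|S|>\sqrt{|\mathcal C|}\log n$. The total time is $\widetilde O(n^\gamma)$.

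Under $\mathbb P_0$, given the graph, $S$ is a sum of $|\mathcal C|$ independent uniform signs. So the error probability is $o(1)$.

Under $\mathbb P$, condition on the earlier trials. Collisions affect an expected $n^{-\Omega(1)}$ fraction of each generation. So in each tree, the number of leaves with no other exposed edge has mean $\Omega(d^r)$ and second moment $O(d^{2r})$. With probability $\Omega(1)$, both trees therefore have $\Omega(d^r)$ such leaves.

Any two such leaves from different trees have compatible free slots. In (M), this holds because $\Delta\ge3$. Exposing the first leaf set one vertex at a time, a Chernoff bound gives $|\mathcal C|=\Omega(d^{2r}/n)$ whp. In particular, $|\mathcal C|\theta^{4r}=\Omega(\log^3n)$.

Given the graph and the labels,
$$|\mathbb ES|=|\mathcal C|\theta^{2r+1}\gg\sqrt{|\mathcal C|}\log n,\qquad\frac{\mathbb ES^2}{(\mathbb ES)^2}=\frac1{|\mathcal C|^2}\sum_{e,e'\in\mathcal C}\theta^{-2|P_e\cap P_{e'}|}.$$
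The terms with $e=e'$ contribute $o(1)$ to this ratio.

For the other terms, condition only on the trees, which satisfy (G1) except with probability $n^{-\omega(1)}$. Each tree then has at most $L^2d^{2r-s}$ ordered pairs of leaves whose last common ancestor is at depth $s$. Two specified edges are both present with probability $O(n^{-2})$. So the sum over $e\ne e'$ has expectation at most
$$O(n^{-2})\Big(\sum_{s\le r}L^2d^{2r-s}\theta^{-2s}\Big)^2=O\big(L^4d^{4r}/n^2\big).$$

By Markov's inequality, with probability $\Omega(1)$ we have both the lower bound on $|\mathcal C|$ and $\mathbb ES^2\le L^5(\mathbb ES)^2$. The Paley–Zygmund inequality shows that each trial succeeds with conditional probability $\Omega(L^{-5})$. Hence one of the $L^6$ trials succeeds whp. This proves Theorem 4. ∎
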